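# Abhyankar valuations, twisted affine spaces and the first order theory of $\mathbb F_q((t))$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Integration on definable sets presupposes a description of those sets. One is available for Henselian fields of characteristic zero, and it underlies the work of Cluckers and Loeser [CL]. For $\mathbb F_q((t))$ with $q$ fixed there is none, and it is not even known whether the first order theory is decidable; see [DL], [C], [K5]. This paper reduces model completeness and decidability of $\mathbb F_q((t))$ to one existence statement about forms of affine space. The reduction is unconditional. **We do not prove the existence statement, so decidability is obtained only conditionally.**

The motivation is an example. Kuhlmann [K1] showed that the direct analogue of the axioms for $\mathbb Q_p$ is incomplete for $\mathbb F_p((t))$, by considering
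$$y_0^p-y_0+ty_1^p+\dots+t^{p-1}y_{p-1}^p=a .$$
This variety becomes an affine space over the algebraic closure. One is led to ask whether varieties of this kind are the only obstruction; compare the problems in [AK] and [K5]. We show that they are, in the following sense.

Let $K$ be a field. A *twisted affine space* over $K$ is an integral closed subvariety of some $\mathbb A^M_K$ whose reduced geometric components are orbits of connected groups of unitriangular matrices. These components are isomorphic to affine spaces [R].

A valued field extension of finite transcendence degree is *Abhyankar* if equality holds in Abhyankar's inequality. In Section 2 we define an elementary class of valued fields of characteristic $p$, called *closed*, which contains $\mathbb F_q((t))$. Consider the statement:

> $(\mathrm U_n)$ Let $Z$ be a twisted affine space of dimension $\le n$ over a closed field $K$, and let $v$ extend the valuation of $K$ to $K(Z)$. Then some Abhyankar extension of the valuation of $K$ to $K(Z)$ has a residue field that embeds over $Kv$ into the residue field of $v$.

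**1.1. Theorem.** *The statement $(\mathrm U_n)$ holds if and only if every valued function field $F$ of transcendence degree $\le n$ over a closed field $K$ has the following property. For each finite $S\subset\mathcal O_F$ there are an Abhyankar extension $v'$ of $v|_K$ to $F$ and a $Kv$-embedding $\iota:Fv'\to Fv$ such that $S\subset \mathcal O_{v'}$ and $\iota(sv')=sv$ for $s\in S$.*

**1.2. Theorem.** *Suppose that $(\mathrm U_n)$ holds for all $n$. Then the theory of $\mathbb F_q((t))$, in the language of rings with a constant for $t$, is model complete and decidable, and $\mathbb F_q(t)^h$ is an elementary substructure.*

Earlier decidability results for $\mathbb F_q((t))$ concern existential sentences. Anscombe and Fehm settled the case without $t$ [AF1]. With $t$, Denef and Schoutens [DS] assume resolution of singularities, and Anscombe, Dittmann and Fehm [ADF] assume a consequence of it; the case of three quantifiers is unconditional [AF2]. Theorem 1.2 treats all sentences. Resolution of singularities is not used, and we do not know whether it implies $(\mathrm U_n)$.

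The closest precursor of Theorem 1.1 is Kuhlmann's density theorem [K2], where $\iota$ takes values in the *perfect hull* of $Fv$. For $\mathbb F_q((t))$ one cannot pass to that hull, because it contains $t^{1/p}$.

The proof is an induction which moves one variable at a time into the base field. This requires closed fields to be stable under Abhyankar extensions. We obtain that from the contraction of degrees by Cartier operators, as in Christol's theorem [Ch]. The main new step, in Section 5, turns a point of unbounded degree into a generic point over an ultraproduct. We also use MacLane's key polynomials, and the familiar device from Berkovich geometry of enlarging the base until a point of type 4 becomes one of type 2.

## 2. Closed fields

**2.1. Conventions.** All fields have characteristic $p>0$. Valuations are additive, of any rank, and possibly trivial. We write $vK$, $Kv$, $\mathcal O_K$ and $K^h$ for the value group, residue field, valuation ring and henselization. We write $\operatorname{gr}K$ for the graded ring of leading terms $\tilde a$.

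Vectors $e_j$ are *valuation independent* over $K$ if $v(\sum a_je_j)=\min v(a_je_j)$ for all $a_j\in K$. A basis with this property is a *valuation basis*. An *Abhyankar element* is one whose powers are valuation independent. If $F/K$ has none, then $Fv/Kv$ is algebraic and $vF/vK$ is torsion.

A *monomial extension* $F(c_1,\dots,c_M)$ is one in which the monomials in the $c_j$ are valuation independent over $F$. Its residue field is purely transcendental over $Fv$.

We use the following known facts.

- **(F1)** An Abhyankar function field has finitely generated residue field and value group extensions. It is defectless if the base is [K3]. Subextensions of Abhyankar extensions are Abhyankar.
- **(F2)** A regular point $\mathfrak p$ of an integral $k$-variety is the centre of an Abhyankar valuation, trivial on $k$, with residue field $k(\mathfrak p)$.
- **(F3)** Let $(\mathcal O,\mathfrak m)$ be a valuation ring. Let $\mathcal O\to B$ be local, flat and essentially of finite presentation, with $B/\mathfrak mB$ a domain. Then $R=B_{\mathfrak mB}$ is a valuation ring with the same value group [MB]. Moreover $B\subset R$, and $B\cap cR=cB$ for $c\in\mathcal O$ (EGA IV, 11.3.7).
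- **(F4)** If a finite dimensional valued vector space has a valuation basis, then so do its subspaces, and any basis can be made a valuation basis by a unitriangular matrix. Over a spherically complete field, valuation bases always exist.
- **(F5)** For $x$ transcendental over $K$, the extension $K(x)/K$ is Abhyankar if and only if $v(x-K^{\rm alg})$ has a maximum.

**2.2.** Let $K$ be Henselian and defectless, with $[K:K^p]$ finite. Then $K$ has a valuation basis over $K^p$ containing $1$. Hence there is an additive map $\ell:K\to K$ with
$$\ell(a^pb)=a\ell(b),\qquad \ell(1)=1,\qquad v(\ell b)\ge v(b)/p .$$

A *Cartier operator* on $K^m$ is an additive map $C$ with $C(a^py)=aC(y)$. It has the form $C(y)_j=\sum_i\ell(c_{ji}y_i)$. Given weights $\gamma_1,\dots,\gamma_m$, put $\nu(y)=\min (v(y_i)+\gamma_i)$. Call $C$ *bounded* if $\nu(Cy)\ge\nu(y)/p$ for all $y$. Testing on the vectors $c_{ji}^{-1}e_i$ shows that this means
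$$v(c_{ji})\ge\gamma_i-p\gamma_j\quad\text{for all } i,j. \tag{2.2.1}$$

**2.3. Definition.** Such a field $K$ is *closed* if it satisfies:

**(C)** For all weights in $\mathbb Q\otimes vK$, every bounded $C$ and every $a\in K^m$, there is $y\in K^m$ with $\nu(y-Cy-a)\ge0$.

For bounded $[K:K^p]$, closedness is expressed by a recursive set of first order axioms. Trivially valued fields with $[K:K^p]$ finite are closed. So is $\mathbb F_q((t))$: by discreteness $\nu(C^ja)\ge0$ for large $j$, and one takes $y=\sum_{i<j}C^ia$.

**2.4. Lemma.** *In a closed field, (C) holds for weights in any ordered $\mathbb Q$-vector space containing $vK$.*

*Proof.* Draw an arrow $i\to j$ when $c_{ji}\ne0$, and let $I$ be the set of indices reachable from a cycle. Then $K^I$ is stable under $C$ and contains $C^ma$. Since $a-C^ma$ lies in the image of $1-C$, we may assume that $I$ contains all indices.

The solution set of the inequalities (2.2.1) is now bounded below in each coordinate, and it is stable under coordinatewise minimum. By Fourier–Motzkin elimination it has a least element $\gamma'$, with coordinates in $\mathbb Q\otimes vK$. As $\gamma'\le\gamma$, a vector $y$ satisfying (C) for $\gamma'$ satisfies it for $\gamma$. ∎

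**2.5. Proposition.** *Let $K$ be closed.*

1. *If $w$ is a coarsening of $v$, then $(K,w)$ is closed, and so is $Kw$ with the induced valuation.*
2. *The henselization of an Abhyankar function field over $K$ is closed.*

*Proof.* (1) Both fields are Henselian, defectless and finite over their $p$-th powers, and $\ell$ induces a suitable map on each.

For $(K,w)$, lift the weights. Then add to all of them one large element of the convex subgroup defining $w$. This makes (2.2.1) true for $v$, and (C) applies.

For $Kw$, lift $a$ and the $c_{ji}$, lifting $0$ to $0$, and solve in $K$. The solution has $w(y)\geq0$, since otherwise $w(Cy)>w(y)$. So it can be reduced.

(2) A finite extension has a valuation basis over $K$, so it satisfies (C) by restriction of scalars. By (F1) and induction, it remains to prove (C) for $E=K(z)^h$. Here $z$ is an Abhyankar element, and either $v(z)=0$ or $v(z)\notin\mathbb Q\otimes vK$.

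Call the elements $cz^j$, with $c\in K$ and $j\in\mathbb Z$, monomials. Extend $\ell$ to $E$ by $\ell(cz^j)=\ell(c)z^{j/p}$ if $p\mid j$, and $\ell(cz^j)=0$ otherwise.

Let $R_0=K[z^{\pm1}]\cap\mathcal O_E$. The ring $\mathcal O_E$ is a filtered colimit of étale $R_0$-algebras. Write each nonzero entry of $a$ and of $(c_{ji})$ as a monomial times a unit. These units lie in the image $A=R_0[x_1,\dots,x_N]$ of one étale algebra. The relative Frobenius of an étale algebra is surjective, so $A=R_0[x_1^p,\dots,x_N^p]$.

Give $R=K[Z^{\pm1},X_1,\dots,X_N]$ the monomial valuation with $v(Z)=v(z)$ and $v(X_i)=0$. Map it to $E$ by $Z\mapsto z$ and $X_i\mapsto x_i$. Let $E_\gamma$ be the image of the elements of value $\ge\gamma$. It is additively spanned by the $\mu x^{p\alpha}$, with $\mu$ a monomial of value $\geq \gamma$. Therefore $\ell(E_\gamma)\subset E_{\gamma/p}$.

The ring $R$ has a finite valuation basis over $R^p$. Choosing lifts on this basis, we lift $\ell$ to a map $\tilde\ell:R\to R$ with $\tilde\ell(f^pg)=f\tilde\ell(g)$ and $v(\tilde\ell g)\ge v(g)/p$. Lift the $c_{ji}$ without lowering their values. This gives a bounded lift $\tilde C$ of $C$ to $R^m$.

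Let $Z^jX^\alpha$ have degree $|j|+|\alpha|$. Then $\deg\tilde Cf\le(\deg f)/p+\text{const}$. So for large $D$ the vectors of degree $\le D$ form a $\tilde C$-stable $K$-space containing a lift of $a$. This space has a finite valuation basis. Apply Lemma 2.4 there and project to $E^m$. ∎

## 3. Approximation by Abhyankar valuations

**3.1. Definition.** Let $F/K$ be a valued function field, and let $S\subset\mathcal O_F$ be finite. An *approximation of $F$ on $S$* is a pair $(v',\iota)$ as in Theorem 1.1. Call $F$ *approximable* if it has one for every $S$.

**3.2. Lemma.** *Let $A\supset S$ be a regular, finitely generated $K$-algebra with fraction field $F$. Suppose given an Abhyankar extension $E/K$, a $K$-morphism $\varphi:A\to E$, and a $Kv$-embedding $\iota$ of $Ev$ into a rational function field $Fv(\xi)$. Assume $\varphi(S)\subset\mathcal O_E$ and $\iota(\varphi(s)v)=sv$ for $s\in S$. Then $F$ has an approximation on $S$.*

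*Proof.* Replace $E$ by the fraction field of $\varphi(A)$. Then $\iota(Ev)\subset k(\xi)$ for some $k\subset Fv$ finitely generated over $Kv$. Restrict the lexicographic $\xi$-adic valuation of $k(\xi)$ to $Ev$, and compose it with the valuation of $E$. We may thus assume $\iota(Ev)\subset Fv$. Now compose the valuation given by (F2) at $\ker\varphi$ with that of $E$. ∎

**3.3. Lemma.** *Let $w$ be a coarsening of $v$. Suppose that $(F,w)/(K,w)$ and all finitely generated subextensions of $Fw/Kw$ are approximable. Then $F/K$ is approximable.*

*Proof.* Take an approximation $(w',\iota)$ of $(F,w)$ on $S$. Compose it with an approximation of $\iota(Fw')$ on $Sw$. ∎

If $w$ is itself Abhyankar, one can take $w'=w$. Then an approximation of $Fw$ on $Sw$ gives one of $F$ on $S$.

**3.4. Lemma.** *Let $K$ be Henselian and defectless. Let $F/K$ be an Abhyankar function field with $vF/vK$ torsion. Then every finite dimensional $K$-subspace $V\subset F$ has a valuation basis.*

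*Proof.* Lift a transcendence basis of $Fv/Kv$ to a tuple $z$, and put $G=K(z)^h$. By (F1), $FG$ has a valuation basis over $G$. By (F4) we may therefore assume $V\subset G$. Then $V$ comes from $A\otimes K$, where $A$ is an étale $\mathcal O_K[z]$-algebra with integral special fibre.

Let $\mathfrak n$ be a closed point of that fibre. It lifts to a point $A\to\mathcal O_{L_{\mathfrak n}}$ with $L_{\mathfrak n}/K$ finite. By (F3), $V\cap\mathcal O_G\subset A_{\mathfrak n}$.

The residues of $V\cap\mathcal O_G$ form a finite dimensional space of regular functions on the special fibre. Choose finitely many $\mathfrak n$ such that no nonzero element of this space vanishes at all of them. Since $vG=vK$, evaluation embeds $V$ isometrically in $\bigoplus L_{\mathfrak n}$. This sum has a valuation basis because $K$ is defectless. ∎

## 4. Descent from ultraproducts

Let $F/K$ be a valued function field. For each $i$ in an index set, let $F_i/F$ be a valued extension whose residue field is $Fv$ or a rational function field over $Fv$. Let $K_i\subset F_i$ be a closed field, Abhyankar over $K$, and assume that $[K_i:K_i^p]$ is bounded. Form ultraproducts $K^*\subset F^*$. Then $K^*$ is closed.

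**4.1. Proposition.** *If $FK^*/K^*$ has an approximation on $S\subset\mathcal O_F$, then so has $F/K$.*

*Proof.* Let $(v',\iota)$ be the approximation, and put $E=(FK^*,v')$. Choose a transcendence basis $z=(z',z'')$ of $E/K^*$. Take the residues of $z'$ algebraically independent over $K^*v$, and the values of $z''$ rationally independent over $vK^*$. Put $G=K^*(z)^h$.

Consider finitely many strict linear inequalities over $vK^*$ satisfied by the values of $z''$. By Fourier–Motzkin elimination, for almost all $i$ they are solvable in an ordered extension of $vK_i$. After adding infinitesimals, the solution is rationally independent over $vK_i$.

Replace the index set by its product with the set of such finite systems, and use a product ultrafilter. Denote the new ultraproducts by a circle, so that $K^*\prec K^\circ$. We obtain monomial extensions $G_i=K_i(z)^h$ with $G\subset G^\circ$.

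The group $vG^\circ/vG$ is torsion free. The extension $G^\circ v/Gv$ is regular, because the ultraproduct of the fields $K_iv(\bar z')$ is regular over $K^\circ v(\bar z')$ [DSc]. By (F1), $EG/G$ is defectless. The fundamental inequality now shows that $E^\circ=EG^\circ$ has residue field $Ev\cdot G^\circ v$. The field $E^\circ$ is an ultraproduct of finite extensions $E_i/G_i$.

Take a finite tuple $u$ in $\mathcal O_E$ containing $S$, $z'$, and lifts of a basis of $Ev$ over $Gv$. For almost all $i$, the residue $\bar u_i$ generates $E_iv$ over $K_iv$. Let $\mathfrak p\subset K^*v[X]$ be the ideal of $\bar u$. Primality and dimension of an ideal are first order properties of the coefficients of its generators [DSc]. So for almost all $i$ the corresponding ideal $\mathfrak p_i$ is the ideal of $\bar u_i$.

Write $\iota(\bar u)=(\xi_i)$, with $\xi_i$ a tuple in $F_iv$. By Zariski's Jacobian criterion there are $h_1,\dots,h_c\in\mathfrak p$, where $c=\operatorname{ht}\mathfrak p$, and derivations $D_1,\dots,D_c$ with $\det(D_jh_l)\notin\mathfrak p$. Each $D_j$ is a partial derivative or a derivation of the coefficient field. Derivations of $K^*v$ are ultraproducts of derivations, since $K^*v$ has a finite $p$-basis. Hence $\xi_i$ is a regular point of $V(\mathfrak p_i)$ for almost all $i$.

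Fix $A$ as in Lemma 3.2. The inclusion $A\subset E$ gives $K$-morphisms $A\to E_i$ for almost all $i$. Compose the valuation of $E_i$ with the one given by (F2) at $\xi_i$. The result is Abhyankar over $K$. Its residue field is $K_iv(\xi_i)\subset F_iv$, and it gives the prescribed residues on $S$. Lemma 3.2 applies. ∎

## 5. Points of unbounded degree

In Sections 5–7 we fix $n\ge1$ and assume that all function fields of transcendence degree $<n$ over closed fields are approximable. For $n=1$ this is trivial. A function field of transcendence degree $n$ over a closed field is called *bad* if it is not approximable.

**5.1. Lemma.** *A bad function field has no Abhyankar element.*

*Proof.* If $x$ is one, then $K(x)^h$ is closed by Proposition 2.5. So $F\cdot K(x)^h$ is approximable over it. Restrict the approximations to $F$. ∎

Write $K_\infty$ for the algebraic closure of $K$ in $F^h$. It need not be closed. Put $\Gamma=\mathbb Q\otimes vF$.

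An irreducible polynomial over $K_\infty$ remains irreducible over the Henselian field $F^h$. Its roots are therefore all at the same distance from any given $x\in F$.

**5.2. Proposition.** *Let $F/K$ be bad, and let $x\in F$ be transcendental over $K$. Then there is $D$ such that the values $v(x-a)$, with $a$ of degree $\le D$ over $K_\infty$, are cofinal in $v(x-K^{\rm alg})$.*

*Proof.* Suppose not, and fix $D$. Choose $\rho\in v(x-K^{\rm alg})$ such that the ball
$$\mathfrak B=\{b\in K^{\rm alg}: v(x-b)\ge\rho\}$$
contains no element of degree $\le D$ over $K_\infty$. By Lemma 5.1 and (F5), there is $a\in K^{\rm alg}$ with $v(x-a)>\rho$.

Form the monomial extension $F(c)$ with $v(c)=\rho$. Put $x'=x+c$ and $M=K(x')$. The leading term of $x'-a$ is $\tilde c$, so $M/K$ is Abhyankar.

*We claim that $1,c,\dots,c^D$ are valuation independent over $M$.*

Let $\phi$ be the minimal polynomial over $K_\infty$ of an element of $\mathfrak B$ of least degree $d$, so $d>D$. All roots of $\phi$ lie in $\mathfrak B$. Thus the leading term $\Phi$ of $\phi(x')$ is a monic polynomial of degree $d$ in $\tilde c$ over $\operatorname{gr}K^{\rm alg}$.

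A nonzero $g\in K_\infty[X]$ of degree $<d$ has no root in $\mathfrak B$. So $g(x')$ has the same leading term as $g(a)$. Expanding polynomials in powers of $\phi$, we see that all leading terms of $K[x']$ lie in $(\operatorname{gr}K^{\rm alg})[\Phi]$. The elements $1,\tilde c,\dots,\tilde c^{\,d-1}$ are linearly independent over that ring. This proves the claim.

Now let $D$ vary, and take a nonprincipal ultraproduct $K^*\subset F^*$ of the pairs $M_D^h\subset F(c_D)^h$. The element $(c_D)=(x'_D)-x$ lies in $FK^*$. By the claim it is an Abhyankar element over $K^*$.

Since $FK^*/K^*$ has transcendence degree $\le n$, it is approximable, by Lemma 5.1 or the induction hypothesis. By Proposition 4.1 so is $F/K$, a contradiction. ∎

## 6. Taylor expansions

**6.1. Proposition.** *Let $F/K$ be bad.*

1. *There is $\gamma\in\Gamma$ such that the coarsening of $v$ by any convex subgroup containing $\gamma$ is Abhyankar.*
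2. *Let $K'\subset F^h$ be algebraic over $K$ and separably closed in $F^h$. Then every finite dimensional $K'$-subspace of $F^h$ is topologically closed.*

*Proof.* Fix $S$ on which $F$ has no approximation.

Choose a $p$-basis $u$ of $K$ whose monomials with exponents $<p$ form a valuation basis over $K^p$. Let $T_K:K\to K[[h]]$ be the Taylor morphism $u_i\mapsto u_i(1+h_i)$. Expanding $a\in K$ over $K^{p^j}$ for every $j$ shows that
$$T_K(a)\in a\,(1+h\,\mathcal O_K[[h]]).$$

By Zariski's criterion we can write $F=K(y)$, with $S$ among the entries of $y$ and $K[y]=K[Y]/(g_1,\dots,g_c)$. We arrange that some $c\times c$ minor $\delta$ of the Jacobian matrix of $T_K(g)$ with respect to $(h,Y)$ is nonzero at $(0,y)$. The entries of $u$ and $y$ not used in this minor form a $p$-basis of $F$.

Let $z$ denote the corresponding variables among $h$ and $Y-y$. The formal implicit function theorem gives series $h(z)$ and $\eta(z)$ without constant term, and a morphism
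$$T:F\to F[[z]],\qquad T|_K=T_K\big|_{h=h(z)},\qquad T(y)=y+\eta(z).$$
Write $Tf=\sum\partial^\alpha f\,z^\alpha$. Up to nonzero factors, the $\partial^\alpha$ are the Hasse derivatives for this $p$-basis. They extend uniquely to $F^h$.

After rescaling, the implicit equations have integral coefficients and unit Jacobian. So there is $b\in F^\times$, with $\gamma_0=v(b)>0$, such that all coefficients of $h(bz)$ and $\eta(bz)$ have positive value.

(1) Let $w$ be a coarsening for which $b$, $\delta$, the nonzero entries of $y$ and the nonzero coefficients of $g$ are units. Let $B$ be the localization of $\mathcal O_{K,w}[Y]/(g)$ at the centre of $w$.

The derivations involved preserve $\mathcal O_{K,w}$ and its maximal ideal, and $\delta$ is a unit. So the $g_j$ reduce to part of a regular system of parameters. Hence $B$ is flat, with regular special fibre.

By (F3) and (F2), some Abhyankar extension of $w|_K$ to $F$ dominates $B$ and has residue field $Kw(yw)$. Thus $Kw(yw)$ has no approximation on $Sw$. By the induction hypothesis it has transcendence degree $n$. This proves (1).

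It also shows that $B=\mathcal O_{F,w}$. So $T$ maps $\mathcal O_{F,w}$ into $\mathcal O_{F,w}[[z]]$ and reduces to $Fw=Kw(yw)$. By formal étaleness the same is true on $F^h$.

(2) Suppose that $f\notin W$ lies in the closure of a finite dimensional $K'$-subspace $W$. Put $F'=FK'(W,f)$.

Since $F'/K'$ is finitely generated and primary, the Noetherian ring $F'\otimes_{K'}F'$ has a single associated prime. By Krull's theorem, the powers of its diagonal ideal have zero intersection. So $f$ and a basis of $W$ remain linearly independent over $K'F'^{p^j}$ for some $j$.

There is therefore an $F'^{p^j}$-linear endomorphism of $F'$ which kills $W$ and sends $f$ to $1$. It is a finite $F'$-linear combination of the $\partial^\alpha$. Apply it to $e=f-f'$, with $f'\in W$ close to $f$. We obtain an integer $N$ and $\gamma_1>0$ such that there are $e\in F^h$ of arbitrarily large value with
$$v(\partial^\alpha e)\le\gamma_1\quad\text{for some }\alpha\text{ with }0<|\alpha|\le N. \tag{6.1.1}$$

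Choose such an $e$ with $v(e)>\max(|\gamma|,2\gamma_1,4N\gamma_0)$, where $\gamma$ comes from the proof of (1). Put $\rho=v(e)/2N$. Coarsen by the convex subgroup generated by $v(e)$ and pass to residue fields. By the proof of (1), all the data descend, and there is still no approximation on $S$. So we may assume that the multiples of $\rho$ are cofinal in $\Gamma$.

For $\sigma\ge\rho$ and $r\in K[y]$, the values $v(\partial^\alpha r)+|\alpha|\sigma$ then tend to infinity. Hence
$$v_\sigma(r)=\min_\alpha\big(v(\partial^\alpha r)+|\alpha|\sigma\big)$$
defines a valuation on $F$ extending $v|_K$. Its residue field embeds over $Kv$ in a rational function field over $Fv$, and the residues of $S$ are unchanged.

Suppose $v_\rho(r)<v(r)$ for some $r\in K[y]$. For a suitable $\sigma>\rho$, the minimum is attained both at $\alpha=0$ and at some $\alpha\ne0$. The leading term of $r$ for $v_\sigma$ is then a nonconstant polynomial in $z$, so $r$ is an Abhyankar element. By Lemma 5.1, $(F,v_\sigma)$ is approximable. By Lemma 3.2, $(F,v)$ has an approximation on $S$, which is false.

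Therefore $v(\partial^\alpha r)\ge v(r)-|\alpha|\rho$ on $K[y]$, and hence on $F$. This extends to $F^h$, because $\mathcal O_{F^h}$ is formally étale over $\mathcal O_F$ and has the same value group. Taking $r=e$ contradicts (6.1.1). ∎

## 7. Reduction to twisted affine spaces

We now prove Theorem 1.1. The statement $(\mathrm U_n)$ is a special case of approximability, with $S$ empty. For the converse, assume $(\mathrm U_n)$, argue by induction on $n$, and suppose that $F/K$ is bad.

**7.1. Choice of the valuation.** For a convex subgroup $\Delta\subset\Gamma$ with coarsening $w$, put $d(\Delta)=\operatorname{trdeg}(Fw/Kw)$. This is nondecreasing in $\Delta$, and $d(0)=0$.

If $d(\Delta)>0$, then $(F,w)$ is approximable by Lemma 5.1. If $d(\Delta)<n$, the induction hypothesis applies to $Fw$. By Lemma 3.3, every bad field therefore satisfies the following alternative:
$$\text{either } d(\Delta)=0\text{ and }(F,w)\text{ is bad,}\quad\text{or } d(\Delta)=n\text{ and }Fw\text{ is bad.} \tag{7.1.1}$$

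Let $\Delta_0$ be the union of the subgroups with $d=0$. Suppose $d(\Delta_0)=n$. Then the corresponding residue field is bad, and its value group is a union of convex subgroups with $d=0$. This contradicts Proposition 6.1(1).

So $d(\Delta_0)=0$. After coarsening by $\Delta_0$, we may assume that $d(\Delta)=n$ for every $\Delta\ne0$. Fix $S$ on which this $F$ has no approximation.

**7.2. Lemma.** *Let $W\subset FK_\infty$ be a finite dimensional $K_\infty$-subspace, and let $f\in FK_\infty\setminus W$. For each $\varepsilon>0$ in $\Gamma$ there is $g\in W$ such that $v(f-g')\le v(f-g)+\varepsilon$ for all $g'\in W$.*

*Proof.* Otherwise the initial segment generated by $v(f-W)$ is invariant under translation by a convex subgroup $\Delta\neq0$. The corresponding coarsening $w$ is Abhyankar.

We first check that $(K_\infty,w)$ is defectless. The extension $F^h/F$ is unramified for $w$. So finite subextensions of $K_\infty/K$ have ramification index at most $(wF:wK)$. Their residual inseparable degree is at most the length of $Fw\otimes_{Kw}(Kw)^{\rm perf}$. They are all defectless. Hence $K_\infty$ is unramified over a finite extension of $K$, and is therefore defectless.

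By Lemma 3.4 and (F4), $w(f-W)$ has a maximum. We may assume that it is $w(f)$. Let $\bar W$ be the set of $w$-residues of the elements $g/f$ with $g\in W$ and $w(g)\ge w(f)$. It is a finite dimensional $K_\infty w$-subspace of $F^hw=(Fw)^h$.

By maximality, $1\notin\bar W$. By $\Delta$-invariance, $1$ lies in the closure of $\bar W$. Hensel's lemma shows that $K_\infty w$ is separably closed in $F^hw$. This contradicts Proposition 6.1(2) for the bad field $Fw$. ∎

**7.3. Passing to the limit.** Take $x\in F$ transcendental over $K$, and put $\Sigma=v(x-K^{\rm alg})$. By Proposition 5.2, the elements $a$ of some fixed degree $D$ over $K_\infty$ give a cofinal subset of $\Sigma$.

Their minimal polynomials have value $D\,v(x-a)$ at $x$. These values are cofinal among the values at $x$ of all monic polynomials of degree $D$. Apply Lemma 7.2 to $f=x^D$ and the polynomials of lower degree. It shows that for each $\varepsilon>0$ there is such an $a$ with $\Sigma\le v(x-a)+\varepsilon$.

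Use as indices the pairs $i=(K_i,a_i)$, where $K_i\subset K_\infty$ is finite over $K$ and $a_i$ has degree $\leq D$ over $K_i$. Choose an ultrafilter along which the $K_i$ exhaust $K_\infty$ and the $v(x-a_i)$ are cofinal in $\Sigma$.

Let $K^*\supset K_\infty$ be the ultraproduct of the $K_i$, inside the ultrapower of $F^h$. Put $F'=FK^*$. By Proposition 4.1, $F'/K^*$ has no approximation on $S$, so it is bad.

From now on $w$ denotes the coarsening by the *infinitesimals*, meaning the values smaller in absolute value than every positive element of $\Gamma$. It restricts to $v$ on $F^h$.

The element $(a_i)$ is algebraic over $K^*$, and it maximizes $w(x-\cdot)$ on $(K^*)^{\rm alg}$. By (F5), $(F',w)$ has an Abhyankar element. By (7.1.1), $(F',w)/(K^*,w)$ is Abhyankar, with residue extension of transcendence degree $n$.

**7.4. Two systems of coordinates.** Note that $F^h$ and $K^*$ are linearly disjoint over $K_\infty$. Choose a finite dimensional $K_\infty$-space $V\subset FK_\infty$ such that the $w$-leading terms of $V\otimes K^*$ generate the graded field $\operatorname{gr}_wF'$ over $\operatorname{gr}_wK^*$.

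Let $e_1,\dots,e_M$ be a basis of $V$, and let $V_{<j}$ be the span of $e_1,\dots,e_{j-1}$. By Lemma 3.4, a unitriangular change of basis gives a $w$-valuation basis $e^*_1,\dots,e^*_M$ of $V\otimes K^*$. Put $\gamma_j=w(e_j^*)$.

The value $\gamma_j$ is an upper bound for $v(e_j+V_{<j})$, and it is an ultralimit of elements of this set. By Lemma 7.2,
$$\text{for each }\varepsilon>0\text{ in }\Gamma\text{ there is }f\in e_j+V_{<j}\text{ with }\gamma_j-\varepsilon\le v(f)\le\gamma_j. \tag{7.4.1}$$
In particular $\Gamma$ is dense in $\Gamma+\sum\mathbb Q\gamma_j$.

Form the monomial extension $F^h(c_1,\dots,c_M)$ with $v(c_j)=\gamma_j$. Let $\Omega$ be a maximal immediate extension of its algebraic closure, and let $\Omega^*$ be the ultrapower of $\Omega$. The coarsening $w$ of $\Omega^*$ by infinitesimals restricts to $v$ on $\Omega$, and $w(c_j)=w(e_j^*)$.

Give $V\otimes\Omega^*$ the norm for which $e^*$ is a $w$-valuation basis with values $\gamma_j$. On $V$ this norm is $v$. Restrict it to $V\otimes\Omega$. Since $\Omega$ is spherically complete, a unitriangular change of $e$ gives a valuation basis $e^0$ of $V\otimes\Omega$.

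By (7.4.1), $e_j^0$ has value $\gamma_j$. Consequently the bases $(e_j^0/c_j)$ and $(e_j^*/c_j)$ differ by a unitriangular matrix with entries in $\mathcal O_{\Omega^*,w}$.

**7.5. The residue variety.** Put $K_1=K^*(c)^h$ and $F_1=F'K_1$, inside $\Omega^*$. Since $F'(c)/F'$ is monomial, Lemma 3.2 shows that $F_1/K_1$ has no approximation on $S$.

For $w$, the extension $F_1/K_1$ is Abhyankar. Its residue field is $K_1w(\zeta)$, of transcendence degree $n$, where
$$\zeta=\big((e_j^*/c_j)w\big)_j .$$

The elements of $Sw\subset Fv$ are algebraic over $Kv$. So $L=K_1w(Sw)$, with the valuation induced by $v$, is a finite extension of $K_1w$. It is closed by Proposition 2.5. Let $Z\subset\mathbb A^M_L$ be the closure of $\zeta$.

**Lemma.** *$Z$ is a twisted affine space.*

*Proof.* Let $X$ be the spectrum of the $K_\infty$-algebra generated by $V$. It has dimension at most $n$ and a tautological point over $\Omega$.

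Let $\mathcal Z\subset\mathbb A^M$ be the reduction of $X$ in the coordinates $e_j^*/c_j$, that is, the special fibre of its closure over the valuation ring of $w$. It is defined over $K_1w$, has dimension at most $n$, and contains $\zeta$.

Let $\mathcal Z_0$ and $\zeta_0$ be the reductions of $X$ and of its tautological point in the coordinates $e^0_j/c_j$. They are defined over $\Omega v$. This field is algebraic over $K(c)v$, because $F/K$ has no Abhyankar element. So $\mathcal Z_0$ and $\zeta_0$ are defined over $L^{\rm alg}\subset\Omega^*w$.

Reduction commutes with extension of valued fields. By 7.4, there is therefore a unitriangular matrix $g$ over $\Omega^*w$ with
$$g\mathcal Z_0=\mathcal Z,\qquad g\zeta_0=\zeta .$$
By the Nullstellensatz, some unitriangular $g_0$ over $L^{\rm alg}$ also maps $\mathcal Z_0$ onto $\mathcal Z$.

Let $H$ be the reduced stabilizer of $\mathcal Z$ in the unitriangular group. Then $\zeta\in Hg_0\zeta_0$. So $\zeta$ lies on an $H^\circ$-orbit defined over $L^{\rm alg}$.

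This orbit is irreducible, and it is closed by the Kostant–Rosenlicht theorem. It lies in $\mathcal Z$, so it has dimension at most $n$. Since $\zeta$ has transcendence degree $n$, the orbit is a geometric component of $Z$. The other components are its conjugates. ∎

Apply $(\mathrm U_n)$ to $L(Z)=F_1w$. Since $Sw\subset L$, the valuation it provides is an approximation of $F_1w/K_1w$ on $Sw$. Composing with $w$ gives an approximation of $F_1/K_1$ on $S$. This contradiction proves Theorem 1.1. ∎

## 8. The theory of $\mathbb F_q((t))$

In this section we assume $(\mathrm U_n)$ for all $n$.

**8.1. Proposition.** *Let $K$ be closed, with nontrivial divisible value group. Let $M/K$ be a valued field extension with $Kv$ existentially closed in $Mv$. Then the field $K$ is existentially closed in $M$.*

*Proof.* Let $F\subset M$ be finitely generated over $K$. Theorem 1.1 gives an Abhyankar valuation $v'$ on $F$ whose residue field embeds in $Mv$ over $Kv$. So $Kv$ is existentially closed in $Fv'$. The group $vK$ is existentially closed in $v'F$, being divisible and nontrivial.

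By [K4], a Henselian defectless field is existentially closed in any Abhyankar extension in which its residue field and value group are existentially closed. Hence $K$ is existentially closed in $F$. ∎

**8.2. Proof of Theorem 1.2.** Let $T_q$ be the theory of closed fields with residue field $\mathbb F_q$ whose value group is a $\mathbb Z$-group with least positive element $v(t)$. Its models have $[K:K^p]=p$, so $T_q$ is recursively axiomatized. In each model,
$$x\in\mathcal O\iff\exists y\ (y^2+y=tx^2),\qquad x\notin\mathcal O\iff x\ne0\text{ and }(tx)^{-1}\in\mathcal O .$$
We may therefore work in the language of rings with $t$.

Let $K\subset M$ be models. To show that $K$ is existentially closed in $M$, we may assume that the pair is $\aleph_1$-saturated. Let $w$ be the coarsening by $\mathbb Z\,v(t)$.

Both $Kw$ and $Mw$ are complete discretely valued fields with uniformizer $t$ and residue field $\mathbb F_q$, so they are equal. The group $wK$ is divisible and nontrivial, and $(K,w)$ is closed. Proposition 8.1 applies. By Robinson's test, $T_q$ is model complete.

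The field $\mathbb F_q(t)^h$ is a model, by Proposition 2.5(2) applied to the trivially valued field $\mathbb F_q$. It embeds into every model. Thus $T_q$ is complete, and hence decidable. It has $\mathbb F_q((t))$ as a model. ∎

**8.3. Remark.** Axiom (C) is not used in Sections 3–7, which apply equally to all Henselian defectless fields with $[K:K^p]$ finite. For that larger class the analogue of $(\mathrm U_n)$ fails for some $n$. Otherwise the axioms shown to be incomplete in [K1] would be complete. Proposition 2.5 is what allows the hypothesis to be imposed on closed fields only.
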